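\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\frakC}{\mathfrak{C}}
\newcommand{\frako}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\covgon}{covgon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Non-Archimedean skeletons and covering gonality}
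\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the covering gonality of a variety from below in terms of a polyhedron in its Berkovich space. Our main result is that the quotient of a product of Drinfeld spaces by an irreducible lattice has covering gonality at least a constant times the covolume of the lattice. This holds for all non-Archimedean local fields, and the lattice may be non-uniform or have torsion. The constant depends only on the dimension and, if there are one-dimensional factors, on a spectral gap. As a consequence, covering gonality and degree of irrationality grow linearly in towers of $p$-adically uniformized Shimura varieties and of Drinfeld modular varieties of any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be a complete, algebraically closed, non-trivially valued non-Archimedean field. A sufficiently nice model of a variety $X$ over $k$ determines a polyhedral \emph{skeleton} in the Berkovich space $X^{an}$ \cite{Ber99}. For the trivially valued counterpart of this construction \cite{Thu}, Ulirsch \cite{Uli} has identified the retraction onto the skeleton with the analytification of a morphism to an Artin fan. Skeletons thus come from algebraic geometry, and one would like to know what they can tell us about it in return.

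For curves there is a good answer. By Baker's specialization lemma \cite{Bak} and a theorem of van Dobben de Bruyn and Gijswijt \cite{DG}, the gonality of a curve is at least the treewidth of its skeleton. Cornelissen, Kato and Kool \cite{CKK} use the expansion of the skeleton to show that the gonality of a Drinfeld modular curve is linear in its index, as Zograf \cite{Zog} and Abramovich \cite{Abr} had shown for classical modular curves.

In higher dimension the role of gonality is played by the \emph{covering gonality} $\covgon(X)$, the least gonality of a family of curves that covers $X$. It is a lower bound for the \emph{degree of irrationality} $\irr(X)$, the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$ (see \cite{BDELU}). An attempt to bound it by means of a skeleton meets two difficulties:
\begin{enumerate}
\item A covering family is only a rational correspondence, of uncontrolled degree over $X$ and with arbitrary ramification. It need not respect a logarithmic structure, so the functoriality of tropicalization does not apply to it.
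\item The skeletons of arithmetic interest are quotients of Euclidean buildings. Garland's method \cite{Gar} controls their cohomology by a local estimate, but over a small residue field the deletion of a few cells destroys this estimate.
\end{enumerate}
We overcome the first difficulty with the Lefschetz trace formula and the second by dilating the building.

\subsection{A specialization inequality}
Let $X$ and $Y$ be varieties of dimension $n\geq1$. A \emph{correspondence of degree $d$} from $X$ to $Y$ is a common finite extension $F$ of $k(X)$ and $k(Y)$ over $k$ with $[F:k(Y)]=d$. In these terms $\covgon(X)$ is the least degree of a correspondence from $X$ to a variety of the form $Z\times\PP^1$.

Write $X^{bir}\subseteq X^{an}$ for the space of absolute values on $k(X)$ that extend the one on $k$. Let $S$ be a finite regular CW complex of dimension $n$ and let $\iota\colon S\to X^{bir}$ be a continuous map, for example the inclusion of a skeleton. A set $U$ of closed cells of $S$ is \emph{$d$-small} if some set of at most $d$ points of $X^{bir}$ meets $\iota(\sigma)$ for every $\sigma\in U$.

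\begin{definition}\label{def_haven}
A \emph{haven of order $d$} for $\iota$ assigns to every $d$-small set $U$ a non-empty subcomplex $S_U\subseteq S$ such that
\begin{enumerate}[(i)]
\item no element of $U$ is a cell of $S_U$;
\item $S_{U'}\subseteq S_U$ whenever $U\subseteq U'$; and
\item $\widetilde H_j(S_U,\Q)=0$ for all $j<n$.
\end{enumerate}
\end{definition}

For $n=1$ this is a variant of the havens by which Seymour and Thomas \cite{ST} characterize treewidth.

\begin{theorem}\label{thm_haven}
Suppose that $\iota$ has a haven of order $d$. If $Y$ is projective and $H^n(Y^{an},\Q)=0$, then every correspondence from $X$ to $Y$ has degree greater than $d$. In particular, $\covgon(X)>d$.
\end{theorem}

\subsection{Varieties uniformized by Drinfeld spaces}\label{sec_main}
Let $K_1,\dots,K_r\subseteq k$ be local fields with valuation rings $O_a$, let $n_1,\dots,n_r\geq1$, and put $n=\sum n_a$. Drinfeld's space $\Omega_a$ is the complement of the $K_a$-rational hyperplanes in $(\PP^{n_a}_k)^{an}$. It carries an action of $G_a=\PGL_{n_a+1}(K_a)$. We write
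\[
\Omega=\prod_a\Omega_a\ ,\qquad G=\prod_aG_a\ ,
\]
and denote by $G_a^1$ the image of $\SL_{n_a+1}(K_a)$ in $G$. The covolume $\vol(\Gamma)$ of a lattice $\Gamma\subseteq G$ is taken for the Haar measure in which $\prod_a\PGL_{n_a+1}(O_a)$ has volume one.

We call $\Gamma$ \emph{irreducible} if, for every $a$, the closure of $\Gamma G^1_a$ contains $\prod_bG_b^1$. If $n_a=1$, averaging over neighbors in the tree of $G_a$ defines an operator $T_a$ on $L^2(\Gamma\backslash G)^{\PGL_2(O_a)}$. We say that $\Gamma$ has \emph{gap $\lambda$} if all of these operators have spectrum in $[-\lambda,\lambda]\cup\{\pm1\}$. Both conditions are empty when $r=1$ and $n\geq2$.

\begin{theorem}\label{thm_main}
For all $n\geq1$ and $0\leq\lambda<1$ there is a constant $c=c(n,\lambda)>0$, independent of the fields $K_a$, with the following property. Let $\Gamma\subseteq G$ be an irreducible lattice with gap $\lambda$ and let $X$ be a variety with $X^{an}\simeq\Gamma\backslash\Omega$. Then
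\[
\covgon(X)>c\cdot\vol(\Gamma)\ .
\]
The same bound holds for the degree of every correspondence from $X$ to a projective variety $Y$ with $H^n(Y^{an},\Q)=0$.
\end{theorem}

The last statement applies, for example, when $Y$ has good reduction, since $Y^{an}$ is then contractible \cite{Ber99}.

\subsection{Complements and applications}

\subsubsection{Shimura varieties}
Consider a central simple algebra of degree $s\geq2$ over a CM field, with an involution of the second kind that has signature $(s-1,1)$ at $r\geq 1$ real places and is definite at the others. The components of the associated Shimura variety are compact quotients of a product of $r$ complex balls of dimension $s-1$. Suppose that under some isomorphism $\C\simeq\C_p$ these $r$ places give distinct primes $v_1,\dots,v_r$ of the totally real subfield, which split in the CM field, and that the algebra has invariant $1/s$ at the corresponding primes above them. If the level is maximal at the $v_a$, every component has the form $\Gamma\backslash\Omega$ over $\C_p$, for a congruence lattice $\Gamma$ in a definite inner form \cite[First Main Theorem]{Var} (see also \cite{RZ}, and \cite[Section 5]{Var} for the quaternionic analogue).

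\begin{corollary}\label{cor_Shimura}
Let $X$ be such a component. There are constants $c_X,C_X>0$ such that every component $X'\to X$ of higher level that is still maximal at $v_1,\dots,v_r$ satisfies
\[
c_X\deg(X'/X)\leq\covgon(X')\leq\irr(X')\leq C_X\deg(X'/X)\ .
\]
\end{corollary}

\subsubsection{Drinfeld modular varieties}
The geometric components of the moduli spaces of Drinfeld modules of rank $n+1$ are quotients of a single Drinfeld space by non-uniform lattices \cite{Dri}. We obtain the analogue of \cite[Theorem D]{CKK} in every higher rank.

\begin{corollary}\label{cor_Drinfeld}
Let $X$ be a geometric component of a Drinfeld modular variety of rank at least three, for any global function field. Then the inequalities of Corollary \ref{cor_Shimura} hold for all components $X'\to X$ of higher level.
\end{corollary}

\subsubsection{Related work}
Gonality is known to tend to infinity in many towers of locally symmetric varieties, by methods that go back to Hwang and To \cite{HwT}; see \cite{BT,Bru}. Those results apply to all curves and not only to covering families, but their bounds are far below the index. I know of no published bound that is linear in the index in dimension at least two. Cartwright \cite{Car} proves a specialization inequality of a different kind, for linear systems on higher-dimensional degenerations.

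Theorem \ref{thm_haven} is in the spirit of Gromov's overlap theorem \cite{Gro} and of its application to Ramanujan complexes in \cite{KKL,EK}. The pruning in Section \ref{sec_chambers} is inspired by the fat faces of \cite{EK}. The use of angles between subspaces to prove vanishing is due to Dymara and Januszkiewicz \cite{DJ}, Kassabov \cite{Kas}, and Grinbaum-Reizes and Oppenheim \cite{GO}. Our dilated buildings are versions of the geodesic powers of Kaufman and Parzanchevski \cite{KP}.

\subsubsection{Limitations}
The method does not reach Shimura varieties without a uniformization of this type, and it gains nothing from level structure at the primes $v_a$. The constant it produces is very small.

\subsection{Conventions}
Varieties are integral, separated, and of finite type over $k$. The cohomology of a compact Hausdorff space is \v Cech cohomology, and $C_\ast$ denotes cellular chains with rational coefficients. We abbreviate $J\cup\{i\}$ to $J\cup i$ and write $\mu(A\mid B)=\mu(A\cap B)/\mu(B)$. For a symmetric matrix, $M\geq\delta$ means that all eigenvalues are at least $\delta$.

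\section{Havens and correspondences}

In this section we prove Theorem \ref{thm_haven}. A correspondence gives a multi-valued map from $S$ to $Y^{an}$, and a haven gives a map back, on the level of chains, such that the composition has no fixed cell.

\begin{lemma}\label{lem_multi}
Let $N$ be a finite simplicial complex with subcomplexes $N_\sigma$, indexed by the closed cells of $S$, such that $N_\tau\subseteq N_\sigma$ for $\tau\subseteq\sigma$. Let $\psi\colon S\to\Sym^eN$ be a continuous map with $\psi(\sigma)\subseteq\Sym^eN_\sigma$. Then there is an augmentation-preserving chain map $\Psi\colon C_\ast(S)\to C_\ast(N)$ with $\Psi(\sigma)\in C_\ast(N_\sigma)$.
\end{lemma}

\begin{proof}
Order the vertices of $N$ and regard it as a simplicial set. Then $\Sym^eN$ is the realization of the simplicial set $N^e/\mathfrak S_e$, and the $\Sym^eN_\sigma$ are subcomplexes. By homotopy extension and cellular approximation inside $\Sym^eN_\sigma$, applied to one cell after another, we may assume that $\psi$ is cellular. Compose $\psi_\ast$ with the map of normalized chain complexes $(a_1,\dots,a_e)\mapsto\frac1e\sum a_i$.
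\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_haven}]
The analytification of a projective variety of dimension $n$ is a compact Hausdorff space of covering dimension at most $n$ \cite[Theorem 3.2.6]{Ber90}. If $Z$ is projective of dimension $n-1$, the fibers of $(Z\times\PP^1)^{an}\to Z^{an}$ are Berkovich projective lines, which are contractible. By the Vietoris--Begle theorem $H^n((Z\times\PP^1)^{an},\Q)=H^n(Z^{an},\Q)=0$. So the second assertion follows from the first.

Suppose that $F$ is a correspondence from $X$ to $Y$ of degree at most $d$. We may shrink $X$ and assume that it is affine. Let $F'$ be the normal closure of $F$ over $k(X)$, let $X'$ be the normalization of $X$ in $F'$, and put $\mathfrak G=\Aut(F'/k(X))$. Since $X'\to X$ is finite, the space
\[
W=S\times_{X^{an}}(X')^{an}
\]
is compact. The projection $g\colon W\to S$ is surjective, and $\mathfrak G$ acts transitively on its fibers, because the extensions of an absolute value to a normal extension are conjugate. Restriction of absolute values from $F'$ to $k(Y)$ defines a continuous map $f\colon W\to Y^{an}$.

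For a closed cell $\sigma$ consider the compact set $Y_\sigma=f(g^{-1}\sigma)$. An absolute value on $k(Y)$ has at most $d$ extensions to $F$. Hence $\{\sigma\mid y\in Y_\sigma\}$ is $d$-small for every $y\in Y^{an}$. Moreover, $y$ has a neighborhood that meets only those $Y_\sigma$ which contain $y$. Choose a finite open cover $\calV$ that refines these neighborhoods and whose nerve $N$ has dimension at most $n$. For a simplex $\nu$ of $N$, let $V_\nu$ be the corresponding intersection, and put
\[
U_\nu=\{\sigma\mid V_\nu\cap Y_\sigma\neq\emptyset\}\ ,\qquad N_\sigma=\{\nu\mid V_\nu\cap Y_\sigma\neq\emptyset\}\ .
\]
The sets $U_\nu$ are $d$-small, and $S_{U_{\nu'}}\subseteq S_{U_\nu}$ when $\nu'$ is a face of $\nu$. By Definition \ref{def_haven} (iii) and induction on $\dim\nu\leq n$, there is an augmentation-preserving chain map
\[
\Phi\colon C_\ast(N)\longrightarrow C_\ast(S)\qquad\text{with}\qquad\Phi(\nu)\in C_\ast(S_{U_\nu})\ .
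\]

Since $H^n(Y^{an},\Q)=0$, there is a finite refinement $\calV'$ of $\calV$ such that the map of nerves $N'\to N$ is zero on $H_n(-,\Q)$. Define $N'_\sigma$ in the same way as $N_\sigma$; it is mapped into $N_\sigma$. A partition of unity gives a map $p\colon Y^{an}\to N'$ with $p(Y_\sigma)\subseteq N'_\sigma$. As $g$ is a quotient map, the rule $g(w)\mapsto(pf(\gamma w))_{\gamma\in\mathfrak G}$ defines a continuous map $S\to\Sym^{|\mathfrak G|}N'$ to which Lemma \ref{lem_multi} applies. Composing with $N'\to N$, we obtain an augmentation-preserving chain map $\Psi\colon C_\ast(S)\to C_\ast(N)$ that vanishes on $H_n$ and satisfies $\Psi(\sigma)\in C_\ast(N_\sigma)$.

If $\nu\in N_\sigma$, then $\sigma\in U_\nu$, so $\sigma$ does not occur in $\Phi(\nu)$. Hence $\Phi\Psi$ has trace zero on every chain group. On the other hand, $\Phi\Psi$ factors through $C_\ast(S_\emptyset)$. So it has trace one on $H_0$ and vanishes on $H_j$ for $0<j<n$. It also vanishes on $H_n$. This contradicts the Hopf trace formula.
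\end{proof}

\section{Chamber systems}\label{sec_chambers}

The results of this section will produce our havens. Fix a non-empty finite set $I$. By a \emph{chamber system} we mean a countable probability space $(C,\mu)$, with all points of positive measure, together with a partition of $C$ into \emph{faces of type $J$} for every $J\subseteq I$. We require that the partitions become finer as $J$ grows, that $C$ is the only face of type $\emptyset$, and that the faces of type $I$ are the points. A \emph{$J$-set} is a union of faces of type $J$.

Let $H_J\subseteq L^2(C,\mu)$ be the space of real functions that are constant on faces of type $J$, and let $E_J$ be the orthogonal projection onto it. For distinct $i,j\notin J$ put
\[
c_J(i,j)=\|E_{J\cup i}E_{J\cup j}-E_J\|\ .
\]
This is the cosine of the angle between the orthogonal complements of $H_J$ in $H_{J\cup i}$ and in $H_{J\cup j}$. The \emph{cosine matrix} $M_L$ of a subset $L\subseteq I$ is the symmetric $L\times L$ matrix with diagonal entries $1$ and off-diagonal entries $-c_{L\setminus\{i,j\}}(i,j)$.

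\subsection{Thick sets}

\begin{definition}
A non-empty finite set $T\subseteq C$ is \emph{$\eps$-thick} if $\mu(T\mid\sigma)\geq1-\eps$ for every face $\sigma$ that meets $T$.
\end{definition}

A finite union of $\eps$-thick sets is $\eps$-thick. Let $H_J(T)$ be the space of functions on $T$ that are constant on faces of type $J$. With the Koszul signs, the inclusions $H_J(T)\subseteq H_{J\cup i}(T)$ turn
\[
K(T)=\bigoplus_{J\subseteq I}H_J(T)
\]
into a cochain complex, graded by $|J|$.

\begin{proposition}\label{prop_exact}
Suppose that $M_L\geq\delta$ for all $L$ and that $2|I|\sqrt\eps<\delta$. If $T$ is $\eps$-thick, then $K(T)$ is exact in all degrees less than $|I|$.
\end{proposition}

\begin{proof}
Extend functions on $T$ by zero. Computing on each face, we find that $\|f-E_Jf\|^2\leq\eps\|f\|^2$ for $f\in H_J(T)$. If $f\in H_{J\cup i}(T)$ and $g\in H_{J\cup j}(T)$ are orthogonal to $H_J(T)$, then $E_Jg=0$, and therefore
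\begin{equation}\label{eq_cos}
|\langle f,g\rangle|\leq|\langle E_{J\cup i}f,E_{J\cup j}g\rangle|+2\sqrt\eps\,\|f\|\|g\|\leq\big(c_J(i,j)+2\sqrt\eps\big)\|f\|\|g\|\ .
\end{equation}

For $R\subseteq L\subseteq I$ consider the complex $K_{R,L}=\bigoplus_{R\subseteq J\subseteq L}H_J(T)$. We show by induction on $|L\setminus R|$ that its cohomology lies in degree $|L|$. This is clear for $R=L$. Otherwise pick $l\in L\setminus R$. The exact sequence
\[
0\longrightarrow K_{R\cup l,L}\longrightarrow K_{R,L}\longrightarrow K_{R,L\setminus l}\longrightarrow0
\]
leaves only degree $|L|-1$ to consider. After a change of signs, a cocycle in this degree is a family $v_i\in H_{L\setminus i}(T)$, for $i\in L\setminus R$, with $\sum v_i=0$. We may take it orthogonal to the coboundaries. This means that $v_i$ and $v_j$ have the same projection to $H_{L\setminus\{i,j\}}(T)$. With $x_i=\|v_i\|$, inequality \eqref{eq_cos} then gives
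\[
\langle v_i,v_j\rangle\geq-\big(c_{L\setminus\{i,j\}}(i,j)+2\sqrt\eps\big)x_ix_j\qquad(i\neq j)\ .
\]
So $0=\|\sum v_i\|^2\geq(\delta-2|I|\sqrt\eps)\sum x_i^2$, and the cocycle vanishes.
\end{proof}

\subsection{Mixing}

\begin{definition}
A pair $(J,L)$ of subsets of $I$ is \emph{$(t,\eta)$-mixing} if
\[
\mu(A\cap B)\leq t\big(\mu(A)+\mu(B)\big)
\]
for every $L$-set $A$ with $E_{J\cap L}1_A\leq\eta$ and every $J$-set $B$. The pair is \emph{elementary} if $|J\setminus L|=|L\setminus J|=1$.
\end{definition}

Suppose that we are given a sequence of classes $\frakC_m$ of chamber systems over $I$. We call $(J,L)$ \emph{uniformly mixing} if for every $t>0$ there is an $\eta>0$ such that, for all sufficiently large $m$, the pair is $(t,\eta)$-mixing in every member of $\frakC_m$.

\begin{lemma}\label{lem_pairs}
If all elementary pairs are uniformly mixing, then all pairs are.
\end{lemma}

\begin{proof}
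If $J\subseteq L$, then $\mu(A\cap B)\leq\eta\mu(B)$. If $L\subseteq J$ and $\eta<1$, then $A$ is empty. For the remaining non-elementary pairs we use induction on the size of the symmetric difference. One of $J\setminus L$ and $L\setminus J$ has at least two elements; let $i$ be one of those elements and put $R=J\cap L$.

Choose $\eta_1\leq1$ such that $(J\cup i,L\cup i)$ is $(t/2,\eta_1)$-mixing. Given $A$ and $B$, consider the $(R\cup i)$-set $D=\{E_{R\cup i}1_A>\eta_1\}$. Then
\[
\mu\big((A\setminus D)\cap B\big)\leq\tfrac t2\big(\mu(A)+\mu(B)\big)\ ,\qquad\mu(D)\leq\mu(A)/\eta_1\ ,\qquad E_R1_D\leq\eta/\eta_1\ .
\]
Now use the induction hypothesis with $t\eta_1/4$ in place of $t$. If $i\in L$, apply it to the pair $(J,R\cup i)$ and the sets $D$ and $B$. If $i\in J$, apply it to the pair $(R\cup i,L)$ and the sets $A$ and $D$. In both cases $\mu(A\cap D\cap B)\leq\frac t2(\mu(A)+\mu(B))$ once $\eta$ is small enough.
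\end{proof}

\subsection{Pruning}

\begin{proposition}\label{prop_prune}
Suppose that all elementary pairs are uniformly mixing, and let $0<\eps<1$. There is a $\gamma>0$ such that, for all sufficiently large $m$ and every member of $\frakC_m$, every finite set $C_0\subseteq C$ with $\mu(C_0)\geq1-\gamma$ contains an $\eps$-thick set.
\end{proposition}

\begin{proof}
Put $N=|I|$ and $\kappa=2^N$. Start with $w_N=1$ and $\eta_{N-1}=\eps$. For $s=N-1,\dots,1$ in turn, put
\[
w_s=4\kappa^2w_{s+1}/\eta_s
\]
and use Lemma \ref{lem_pairs} to choose $0<\eta_{s-1}\leq\eta_s$ such that all pairs are $(1/w_s,\eta_{s-1})$-mixing for large $m$. Finally put $\gamma=\eta_0/(\kappa w_1)$.

We let a set $B=\bigcup_{J\neq\emptyset}B_J$ grow, where $B_J$ is a $J$-set. At the start $B_I=C\setminus C_0$ and the other $B_J$ are empty. Call a face $\sigma$ of type $J\neq I$ \emph{overloaded} if $\sigma\not\subseteq B$ and $\mu(B\mid\sigma)>\eta_{|J|}$. We stop if no face is overloaded, or if the face of type $\emptyset$ is. Otherwise we take an overloaded face with $|J|$ minimal and add it to $B_J$. The process ends, because $C_0$ is finite. It suffices to show that $\mu(B)\leq\eta_0$ at the end, for then no face is overloaded and $C\setminus B$ is $\eps$-thick.

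For the final sets put $\beta=\max_J\mu(B_J)/w_{|J|}$. Fix $J$ with $s=|J|<N$. Just before a face $\sigma$ is added to $B_J$, it is disjoint from $B_L$ for all $L\subseteq J$. So at that moment there is an $L\not\subseteq J$ with $\mu(B_L\mid\sigma)>\eta_s/\kappa$. Let $B_{J,L}$ be the union of the added faces for which this holds with a given $L$. We claim that
\begin{equation}\label{eq_BJL}
\mu(B_{J,L})\leq2\kappa w_{s+1}\beta/\eta_s\ .
\end{equation}
If $|L|>s$, this follows from $(\eta_s/\kappa)\mu(B_{J,L})\leq\mu(B_L)\leq w_{s+1}\beta$.

Suppose that $l=|L|\leq s$, so that $R=J\cap L$ has at most $l-1$ elements. For every face $\rho$ of type $R$, take the set $B_L\cap\rho$ at the last moment at which $\mu(B\mid\rho)\leq\eta_{|R|}$, or the empty set if there is no such moment. The union $A\subseteq B_L$ of these sets is an $L$-set with $E_R1_A\leq\eta_{l-1}$. Just before a face $\sigma\subseteq B_{J,L}$ was added, the face of type $R$ containing it was neither contained in $B$ nor, by minimality, overloaded. Hence $\mu(A\mid\sigma)>\eta_s/\kappa$. Since $w_l\geq w_s\geq2\kappa/\eta_s$, mixing gives
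\[
\frac{\eta_s}\kappa\mu(B_{J,L})\leq\mu(A\cap B_{J,L})\leq\frac{\mu(B_L)+\mu(B_{J,L})}{w_l}\leq\beta+\frac{\eta_s}{2\kappa}\mu(B_{J,L})\ .
\]
This proves \eqref{eq_BJL}.

Summing over $L$, we find $\mu(B_J)\leq w_s\beta/2$. So the maximum defining $\beta$ is attained at $J=I$, and $\beta\leq\gamma$. Therefore $\mu(B)\leq\kappa w_1\gamma=\eta_0$.
\end{proof}

\section{Flags over finite local rings}

Let $O$ be the valuation ring of a local field, with uniformizer $\pi$ and with $q$ elements in its residue field. Put $\frako=O/\pi^m$. A \emph{summand} of $\frako^d$ is a free direct summand, and all finite sets in this section carry the uniform probability measure. We need two estimates that are uniform in $q$ and $m$. The first is due to Kaufman and Parzanchevski \cite{KP}.

\begin{lemma}\label{lem_plane}
Call the summands of $\frako^3$ of rank one and two \emph{points} and \emph{lines}. The operator $T$ that averages a function on points over each line has norm at most $\sqrt q/(q+1)\leq\sqrt2/3$ on functions of mean zero.
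\end{lemma}

\begin{proof}
Every point lies on $\nu=(q+1)q^{m-1}$ lines, and every line contains $\nu$ points. Two points that agree modulo $\pi^j$ but not modulo $\pi^{j+1}$ are spanned by $e_1$ and $e_1+\pi^je_2$ in a suitable basis, so they lie on $q^j$ common lines. For $j\geq1$ let $P_j$ be the average over the $q^{2(m-j)}$ points of a class modulo $\pi^j$. On functions of mean zero we get
\[
\nu^2T^\ast T=\sum_{j=1}^{m-1}(q^j-q^{j-1})q^{2(m-j)}P_j+q^mP_m\ .
\]
The coefficients are positive and add up to $q^{2m-1}$.
\end{proof}

The bound in Lemma \ref{lem_plane} does not improve as $m$ grows. Small sets, however, mix arbitrarily well.

\begin{lemma}\label{lem_flags}
Let $0<a<b<d$ and $0<t\leq1$. Let $A$ and $B$ be sets of summands of $\frako^d$ of ranks $a$ and $b$, with densities $\alpha$ and $\beta$. If $\min(\alpha,\beta)\leq t^{2d^2+1}/8$, then a random flag $P\subseteq Q$ of these ranks lies in $A\times B$ with probability at most $t(\alpha+\beta)$.
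\end{lemma}

\begin{proof}
Write $\frako^d=\frako^a\oplus\frako^{b-a}\oplus\frako^{d-b}$. For matrices $x,y,z,w$ of the appropriate sizes put
\[
P_{x,z}=\{(u,xu,zu)\}\ ,\qquad Q_{y,w}=\{(u,v,wu+yv)\}\ .
\]
Then $P_{x,z}\subseteq Q_{y,w}$ if and only if $z=w+yx$. Fix $\gamma\in\GL_d(\frako)$ and put $f(x,z)=1_A(\gamma P_{x,z})$ and $g(y,w)=1_B(\gamma Q_{y,w})$. Let $\alpha_\gamma$ and $\beta_\gamma$ be the means of these functions. The probability in question is the average over $\gamma$ of
\[
\mathbb E_{x,y,w}\,f(x,w+yx)g(y,w)=\sum_\xi\mathbb E_{x,y}\,\widehat f(x,\xi)\overline{\widehat g(y,\xi)}\,\xi(yx)\ ,
\]
where $\xi$ runs over the additive characters of the group of matrices $z$.

Let $l\geq0$. At most $q^{ld^2}$ characters are trivial on the multiples of $\pi^l$, and each of them contributes at most $\alpha_\gamma\beta_\gamma$ in absolute value. Any other $\xi$ restricts on some matrix entry to a character of $\frako$ that is non-trivial on $\pi^l\frako$. As $y$ varies, the character $x\mapsto\xi(yx)$ then runs uniformly through a group of order at least $q^{l+1}$. By Parseval's identity the term of $\xi$ is at most $q^{-(l+1)/2}\|\widehat f(\cdot,\xi)\|\|\widehat g(\cdot,\xi)\|$ in absolute value. So the sum is at most
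\[
q^{ld^2}\alpha_\gamma\beta_\gamma+q^{-(l+1)/2}\sqrt{\alpha_\gamma\beta_\gamma}\ .
\]
The $P_{x,z}$ make up a proportion greater than $\prod_{i\geq1}(1-2^{-i})>1/4$ of all summands of rank $a$, so $\alpha_\gamma\leq4\alpha$. The averages of $\alpha_\gamma$ and $\beta_\gamma$ are $\alpha$ and $\beta$. Hence the probability is at most $4q^{ld^2}\alpha\beta+q^{-(l+1)/2}\sqrt{\alpha\beta}$. If $l$ is maximal with $q^l\leq t^{-2}$, both terms are at most $t(\alpha+\beta)/2$.
\end{proof}

\section{From lattices to chamber systems}\label{sec_dilate}

We return to the notation of Section \ref{sec_main} and fix $n_1,\dots,n_r$ and $\lambda$. Let $G_a^+\subseteq G_a$ be the open normal subgroup of index $n_a+1$ that consists of the classes of matrices with unit determinant. Put $G^+=\prod G_a^+$ and $\Gamma^+=\Gamma\cap G^+$.

\subsection{The dilated building}
Let $m$ be an even positive integer and let $I$ be the disjoint union of the sets $I_a=\{0,\dots,n_a\}$. For $i\in I_a$ let $x_i$ be the vertex of the Bruhat--Tits building $\calB_a$ of $G_a$ that is given by the module
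\[
\Lambda_i=(\pi_a^mO_a)^i\oplus O_a^{\,n_a+1-i}\ .
\]
The convex hull $\Delta_a$ of these vertices is an alcove dilated by the factor $m$. It is a subcomplex of $\calB_a$ with at most $(m+1)^{n_a}$ vertices.

For $J\subseteq I$ let $G_{a,J}\subseteq G_a^+$ be the subgroup fixing all $x_i$ with $i\in J\cap I_a$, and put $G_J=\prod_aG_{a,J}$. We define a chamber system
\[
C=\Gamma^+\backslash G^+/G_I
\]
whose faces of type $J$ are the double cosets $\Gamma^+gG_J$ and whose measure is the normalized Haar measure. Then $H_J$ is the space of $G_J$-invariant vectors in $L^2(\Gamma^+\backslash G^+)$. Let $\frakC_m$ be the class of these chamber systems, for all choices of local fields and all irreducible lattices with gap $\lambda$.

\begin{lemma}\label{lem_irred}
If $J\cap I_a=\emptyset$, there is only one face of type $J$. Every $f\in H_I$ of mean zero is orthogonal to all $G_a^1$-invariant vectors.
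\end{lemma}

\begin{proof}
The set $\Gamma^+G_a^1G_I$ is closed, since $G_I$ is open. By irreducibility it contains $(\prod_bG_b^1)G_I$. This is all of $G^+$, because $G_I$ contains the diagonal matrices with unit entries. The first claim follows. Since $G_a^1$ is normal, the projection of $f$ to the $G_a^1$-invariant vectors is invariant under $G_a^1G_I$. So it is constant, and hence zero.
\end{proof}

Now let $i,j\notin J$ be distinct. If they belong to different factors, then $E_{J\cup i}E_{J\cup j}=E_J$, since the factors commute. So $c_J(i,j)=0$ in this case. For $i,j\in I_a$ we distinguish whether or not $J$ meets $I_a$.

\subsection{Global angles}

\begin{lemma}\label{lem_decay}
If $i,j\in I_a$ and $J\cap I_a=\emptyset$, then $c_J(i,j)\to0$ as $m\to\infty$, uniformly on $\frakC_m$.
\end{lemma}

\begin{proof}
Let $f\in H_{J\cup i}$ and $g\in H_{J\cup j}$ be unit vectors of mean zero, with $i<j$, and write $q$ for the order of the residue field of $K_a$.

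For $n_a\geq2$ we use the standard argument for the decay of matrix coefficients (see \cite[Chapter V]{HT}). Choose three distinct coordinates $u,v,w$ with $i<u\leq j$ and with $v$ outside this range. They determine a subgroup $\SL_2(K_a)\ltimes K_a^2$, in which $\SL_2$ acts on the plane spanned by $e_u$ and $e_v$, and $K_a^2$ adds vectors of this plane to $e_w$. The modules $\Lambda_i$ and $\Lambda_j$ define two vertices $p,p'$ at distance $m$ in the tree of $\SL_2$. Their stabilizers fix $f$ and $g$ respectively.

Every $K_a^2$-invariant vector is $G_a^1$-invariant \cite{HM}. So, by Lemma \ref{lem_irred}, the spectral measures of $f$ and $g$ for $K_a^2$ have no mass at the origin. Push them forward to $\PP^1(K_a)$, the set of ends of the tree. By invariance they become the uniform measures as seen from $p$ and $p'$. Let $\mathcal E$ be the set of ends whose ray from $p$ passes through the midpoint of $[p,p']$. It has measure at most $2^{-m/2}$ from $p$, and its complement has measure at most $2^{-m/2}$ from $p'$. Splitting $\langle f,g\rangle$ by the spectral projection of $\mathcal E$, we find $|\langle f,g\rangle|\leq2\cdot2^{-m/4}$.

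For $n_a=1$, extend $f$ and $g$ by zero to $\Gamma\backslash G$. The average over the sphere of radius $m$ in the tree is $\phi_m(T_a)$, where
\[
\phi_0=1\ ,\qquad\phi_1(t)=t\ ,\qquad q\phi_{l+1}(t)=(q+1)t\phi_l(t)-\phi_{l-1}(t)\ .
\]
Thus $\langle f,g\rangle=\langle\phi_m(T_a)f,g_0\rangle$ for a $\PGL_2(O_a)$-invariant translate $g_0$ of $g$. Eigenvectors of $T_a$ with eigenvalue $\pm1$ are $G_a^1$-invariant, so they are orthogonal to $f$. For $|t|\leq\lambda$ both roots of $qz^2-(q+1)tz+1$ have absolute value at most $\rho=\max(\lambda,2^{-1/2})$. Hence $|\langle f,g\rangle|\leq2m\rho^{m-2}$.
\end{proof}

\subsection{Local angles}\label{sec_local}
Suppose that $J$ meets $I_a$, so that $G_{a,J}$ is compact. Extend the chain of modules periodically by $\Lambda_{l+n_a+1}=\pi_a^m\Lambda_l$. The members indexed by $J\cap I_a$ cut one period into \emph{blocks} $\Lambda_l/\Lambda_{l'}$, which are free over $\frako=O_a/\pi_a^m$. Block diagonal matrices realize all tuples of automorphisms of the blocks. Every $i\in I_a\setminus J$ determines a non-zero proper summand of one block, and $G_{a,J}/G_{a,J\cup i}$ is the set of all summands of that rank in that block. For two such indices $i,j$, a random element of $G_{a,J}$ yields
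\begin{itemize}
\item two independent random summands, if the blocks are different; and
\item a random flag $P\subseteq Q$, if they are the same.
\end{itemize}
In both cases $G_{a,J\cup i}$ and $G_{a,J\cup j}$ generate $G_{a,J}$. In the second case this is because the stabilizers of two standard summands of different ranks together contain the diagonal matrices and all elementary matrices next to the diagonal, and these generate $\GL_d(\frako)$.

Let $\bar c_J(i,j)$ be the analogue of $c_J(i,j)$ in $L^2(G_{a,J})$. By restricting functions to the cosets of $G_{a,J}$ we see that $c_J(i,j)\leq\bar c_J(i,j)$.

\begin{proposition}\label{prop_mixing}
All elementary pairs are uniformly mixing for the classes $\frakC_m$.
\end{proposition}

\begin{proof}
Let $A$ be a $(J\cup i)$-set with $E_J1_A\leq\eta$ and let $B$ be a $(J\cup j)$-set. We always have
\[
\mu(A\cap B)\leq\eta\mu(B)+c_J(i,j)\sqrt{\mu(A)\mu(B)}\ .
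\]
This settles the cases of different factors and of different blocks, where $c_J(i,j)=0$, as well as the case of Lemma \ref{lem_decay}. In the remaining case $i$ and $j$ belong to one block, of rank at most $n+1$. On every coset of $G_{a,J}$ the set $A$ has density at most $\eta$. We apply Lemma \ref{lem_flags} on each coset and integrate.
\end{proof}

\begin{proposition}\label{prop_cosine}
For all sufficiently large $m$, every member of $\frakC_m$ satisfies $M_L\geq1/20$ for all $L\subseteq I$.
\end{proposition}

\begin{proof}
The matrix $M_L$ is the direct sum of its submatrices indexed by the sets $L\cap I_a$. Those of size at most two are handled by Lemma \ref{lem_decay}. A lower bound for a symmetric matrix with non-positive off-diagonal entries remains valid when these entries are moved towards zero. So it is enough to consider a single factor, a set $L\subseteq I_a$ with $|L|\geq3$, and the matrix $\overline M_L$ formed with the numbers $\bar c$.

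For $L=I_a$ the entry at $(i,j)$ vanishes unless $i$ and $j$ are cyclically adjacent. In that case they lie in a block of rank three, and Lemma \ref{lem_plane} applies. Hence
\[
\overline M_{I_a}\geq1-2\sqrt2/3>1/20\ .
\]

We now pass from $L$ to $L\setminus l$, where $|L|\geq4$. Write $-c_{ij}$ for the off-diagonal entries of $\overline M_L$, so that $c_{ij}<1$. For distinct $i,j\in L\setminus l$ put $J=L\setminus\{i,j,l\}$ and $c=\bar c_J(i,j)$. We claim Kassabov's inequality \cite{Kas}
\begin{equation}\label{eq_Kassabov}
c\leq\frac{c_{ij}+c_{il}c_{jl}}{\sqrt{(1-c_{il}^2)(1-c_{jl}^2)}}\ .
\end{equation}
We may assume that $c>0$. Work in the space of functions on the finite set $G_{a,J}/G_{a,L}$. Choose unit vectors $f\in H_{J\cup i}$ and $g\in H_{J\cup j}$ of mean zero with $E_{J\cup j}f=cg$ and $E_{J\cup i}g=cf$. If $E_{J\cup l}f=0$, then $c\leq c_{ij}$. Otherwise let $h$ be the unit vector in the direction of $E_{J\cup l}f$. No two of $f,g,h$ are proportional, by the generation statement in Section \ref{sec_local}. We have
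\[
\big|\big\langle f-\langle f,h\rangle h,\,g-\langle g,h\rangle h\big\rangle\big|=\big|\langle f-E_{J\cup l}f,\,g-E_{J\cup l}g\rangle\big|\leq c_{ij}\,\|f-\langle f,h\rangle h\|\,\|g-\langle g,h\rangle h\|\ .
\]
So the angle at $h$ of the spherical triangle $fgh$ has cosine at most $c_{ij}$ in absolute value. Since $E_{J\cup j}f$ is a multiple of $g$ and $E_{J\cup i}g$ is a multiple of $f$, the same computation bounds the cosines at $g$ and at $f$ by $c_{il}$ and $c_{jl}$. The triangle is therefore non-degenerate, and the spherical law of cosines for angles gives \eqref{eq_Kassabov}.

The Schur complement of the entry $(l,l)$ in $\overline M_L$ is at least $1/20$. Its diagonal entries are $1-c_{il}^2\leq1$ and its other entries are $-(c_{ij}+c_{il}c_{jl})$. Rescaling it to have unit diagonal preserves the lower bound. By \eqref{eq_Kassabov} we conclude that $\overline M_{L\setminus l}\geq1/20$.
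\end{proof}

\section{Uniformization and gonality}

In this section we deduce Theorem \ref{thm_main} and its corollaries. We first recall the skeleton of $\Omega$. A point of the building $\calB=\prod\calB_a$ is a tuple of classes of norms on the spaces of linear forms $K_a^{n_a+1}$. Each norm has an orthogonal basis, and the Gauss norm in these bases is a point of $\Omega$. This defines a continuous $G$-equivariant injection $\calB\to\Omega$.

At a Gauss point, the transcendence degree of the residue field and the rational rank of the value group, both taken relative to $k$, add up to $n$. The quotient map $\Omega\to X^{an}$ induces finite extensions of completed residue fields, so it preserves this number. By Abhyankar's inequality it therefore restricts to a map
\[
\operatorname{pr}\colon\calB\longrightarrow X^{bir}\ ,
\]
whose non-empty fibers are the $\Gamma$-orbits.

Call $J\subseteq I$ \emph{full} if it meets every $I_a$. The full sets index the faces $\Delta_J$ of the polytope $\Delta=\prod\Delta_a$, and $\dim\Delta_J=|J|-r$. For a finite set $T\subseteq C$ let $S(T)$ be the quotient of $T\times\Delta$ in which $(b,x)$ and $(b',x)$ are identified whenever $x\in\Delta_J$ and $b,b'$ lie in the same face of type $J$. This is a regular CW complex, whose $n$-cells are the elements of $T$. Since $G_J$ fixes $\Delta_J$ pointwise, there is a continuous map
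\[
\iota\colon S(T)\longrightarrow X^{bir}\ ,\qquad(\Gamma^+gG_I,x)\longmapsto\operatorname{pr}(gx)\ .
\]

\begin{lemma}\label{lem_acyclic}
If $T$ is non-empty and $K(T)$ is exact in degrees less than $|I|$, then $\widetilde H_j(S(T),\Q)=0$ for $j<n$.
\end{lemma}

\begin{proof}
The constant functions form an exact subcomplex of $K(T)$. So the quotient $Q$ is also exact in degrees less than $|I|=n+r$. By Lemma \ref{lem_irred} only full sets contribute to $Q$. Up to signs and a shift by $r$, the terms of $K(T)$ with $J$ full form the real cellular cochain complex of $S(T)$, and the constants in these terms form that of $\Delta$. The quotient of these two complexes is again $Q$. Hence $H^j(\Delta,\mathbb R)\to H^j(S(T),\mathbb R)$ is an isomorphism for $j<n$.
\end{proof}

\begin{lemma}\label{lem_count}
The elements of $C$ whose closed cell meets a given fiber of $\iota$ have total measure at most $2^n(m+1)^n/\vol(\Gamma)$.
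\end{lemma}

\begin{proof}
Let the fiber lie over $\operatorname{pr}(x)$, and let $v$ be a vertex of the smallest cell of $\calB$ that contains $x$. If the subcomplex $g\Delta$ meets $\Gamma x$, then $gw\in\Gamma v$ for one of the at most $(m+1)^n$ vertices $w$ of $\calB$ in $\Delta$. For fixed $w$, these $g$ form the image in $\Gamma\backslash G$ of one coset of the stabilizer of $w$, which has volume at most one. On the other hand, $\Gamma^+\backslash G^+$ is an open subset of $\Gamma\backslash G$ of volume at least $\vol(\Gamma)/[G:G^+]\geq2^{-n}\vol(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For given $n$ there are finitely many tuples $(n_1,\dots,n_r)$, so we may fix one. Choose $\eps>0$ with $2|I|\sqrt\eps<1/20$. By Proposition \ref{prop_mixing} we may apply Proposition \ref{prop_prune}, which gives a constant $\gamma$. Fix an even $m$ that is large enough for Propositions \ref{prop_prune} and \ref{prop_cosine}, and put
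\[
c=\frac\gamma{2^{n+1}(m+1)^n}\ .
\]
None of these choices depends on the local fields or on $\Gamma$.

Let $d\leq c\vol(\Gamma)$. Choose a finite set $C_1\subseteq C$ of measure at least $1-\gamma/2$ and put $S=S(C_1)$. For a $d$-small set $U$, let $C_U$ consist of those elements of $C_1$ whose closed cell contains no cell from $U$. By Lemma \ref{lem_count} we have $\mu(C_U)\geq1-\gamma$, so $C_U$ contains an $\eps$-thick set. Let $T_U$ be the union of all $\eps$-thick subsets of $C_U$, which is again $\eps$-thick, and put $S_U=S(T_U)$.

Conditions (i) and (ii) of Definition \ref{def_haven} hold by construction. Condition (iii) follows from Propositions \ref{prop_cosine} and \ref{prop_exact} and Lemma \ref{lem_acyclic}. So $\iota$ has a haven of order $d$, and Theorem \ref{thm_haven} excludes correspondences of degree $d$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_Shimura} and \ref{cor_Drinfeld}]
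Covering gonality and degree of irrationality do not change under an isomorphism $\C\simeq\C_p$. In both corollaries $X'\to X$ is uniformized by an inclusion of lattices $\Gamma'\subseteq\Gamma$ of index $\deg(X'/X)$. For Drinfeld modular varieties we have $r=1$ and $n\geq2$, so the hypotheses of Theorem \ref{thm_main} are empty.

For Shimura varieties, $\Gamma'$ contains the image of a congruence subgroup of the simply connected group with finite index. It is therefore irreducible by strong approximation. If $s=2$, the Jacquet--Langlands correspondence and the Gelbart--Jacquet bound \cite{GJ} show that the eigenvalues of $T_a$ other than $\pm1$ have absolute value at most $(q^{3/4}+q^{1/4})/(q+1)<0.96$, where $q$ is the order of the residue field. So $\Gamma'$ has gap $0.96$.

In both cases we obtain
\[
c\vol(\Gamma)\deg(X'/X)<\covgon(X')\leq\irr(X')\leq\irr(X)\deg(X'/X)\ .\qedhere
\]
\end{proof}

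\end{document}
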